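\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\sE}{\mathsf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tf}{\mathrm F}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[SOS with pinning up to the wetting and roughening points]{Typical height and limit shape of the (2+1)-D Solid-on-Solid surface with pinning, up to the wetting and roughening points}
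\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the (2+1)-dimensional solid-on-solid surface in an $N\times N$ box, above a wall that rewards each contact by $h$. For every inverse temperature $\beta$ in the rigid phase, we show that the wetting point is $h_w=-\log(1-e^{-4\beta})$ and that, uniformly in $0\le h\le h_w$, the typical height is
$$H=\frac1{4\beta}\log\left(N(h_w-h)+N^{2/3}\right)+O(1).$$
We identify the integer $H$ exactly, apart from narrow transition windows in which it is one of two consecutive values. Outside these windows we prove that the surface is a stack of plateaus bounded by arcs of Wulff shapes. Earlier results with pinning gave the height up to $O(1)$ for fixed $h<h_w$ and $\beta\ge1$, and up to one unit for $h=h_w$ and large $\beta$. The proofs use no cluster expansion. The range of temperatures is new even for $h=0$.
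\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The solid-on-solid (SOS) model represents a crystal surface by an integer height at each lattice site. For a finite set $V\subset\Z^2$, let $\sE(V)$ be the set of nearest-neighbor edges with an endpoint in $V$. The SOS measure with inverse temperature $\beta>0$ and boundary condition $\zeta$ is
$$\bP_V^\zeta(\phi)=\frac1{Z_V^\zeta}\exp\Big(-\beta\sum_{xy\in\sE(V)}|\phi(x)-\phi(y)|\Big),\qquad \phi\in\Z^{\Z^2},\quad \phi=\zeta\text{ off }V.$$
We write $\bP_V=\bP_V^0$, and we call $\beta$ \emph{rigid} if $\sup_V\bE_V[\phi(0)^2]<\infty$. The rigid values form a half-line $(\beta_R,\infty)$; see Lemma~\ref{lem:gin} for monotonicity and \cite{Lam} for openness. The roughening point $\beta_R$ is positive \cite{FS}. Peierls' argument gives $\beta_R<1$, and simulations suggest $\beta_R\approx0.806$ (see \cite{CLMST14}). We use the following sharpness theorem of Lammers.

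\begin{theorema}[{\cite[Theorem 1]{Lam}}]\label{th:lam}
If $\beta$ is rigid, then $\bP_V$ converges locally to a measure $\bP$ as $V\uparrow\Z^2$, and $\bE[\sgn\phi(x)\sgn\phi(y)]\le Ce^{-c|x-y|}$ for some $c,C>0$.
\end{theorema}

\subsection{The surface above a wall}
Let $\Lambda_N=\llbracket1,N\rrbracket^2$. Conditioning $\bP_{\Lambda_N}$ on $\phi\ge0$ pushes the surface to a height of order $\log N$ \cite{BEF}. Caputo, Lubetzky, Martinelli, Sly and Toninelli showed that this height is $\frac1{4\beta}\log N+O(1)$ for $\beta\ge1$ \cite{CLMST14}. For large $\beta$ they also determined the exact height and the limit shape of the level lines, for most $N$ \cite{CLMST16}. The remaining values of $N$ are treated in \cite{CL}, and the fluctuations of the level lines in \cite{CHKS}. These works too require $\beta$ to be large.

\subsection{The surface with pinning above a wall}
For $h\ge0$ and $\zeta\ge0$ define
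$$\bbP_V^{\zeta,h}(\phi)\propto\bP_V^\zeta(\phi)\,e^{h|\{x\in V:\,\phi(x)=0\}|}\,\ind_{\{\phi\ge0\}},\qquad \bbP_N^h=\bbP_{\Lambda_N}^{0,h}.$$
Let $\tf(\beta,h)$ be the free energy per site of $\bbP_N^h$, and set
$$h_w=-\log(1-e^{-4\beta}).$$
Chalker \cite{Cha} showed that $\tf(\beta,h)=\tf(\beta,0)$ for $h\le h_w$. Lacoin \cite{Lac1} proved that $h_w$ is the exact wetting point whenever the Peierls contour sum converges, and he analyzed the localized phase $h>h_w$ in \cite{Lac2}. Two results describe the height for $h\le h_w$.

\begin{theorema}[Feldheim and Yang \cite{FY}]\label{th:FY}
Fix $\beta\ge1$ and $h\in(0,h_w)$. For every large fixed $m$, with probability tending to one, at most $3e^{-2\beta m}N^2$ sites satisfy $|\phi(x)-\lfloor\frac1{4\beta}\log N\rfloor|\ge m$.
\end{theorema}

\begin{theorema}[Chen, Gheissari and Lubetzky \cite{CGL}]\label{th:CGL}
Let $\beta$ be large and $h=h_w$, and put $k=\lfloor\frac1{6\beta}\log N+\frac13\rfloor$. With probability tending to one, all but $CN^2/\beta$ sites have height $k-1$ or $k$.
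\end{theorema}

Feldheim and Yang conjectured that, for $h<h_w$, the surface concentrates on two heights $\lfloor\frac1{4\beta}\log N\rfloor-c(h)$ and $\lfloor\frac1{4\beta}\log N\rfloor-c(h)-1$, with $c(h)\to\infty$ as $h\uparrow h_w$. They also asked for shape theorems for $h<h_w$ and for $h=h_w$. A Wulff limit at $h_w$ is predicted in \cite{CGL} as well. We address these questions in the whole rigid phase.

\subsection{The delocalized phase}
From now on $\beta>\beta_R$ is fixed.

\begin{proposition}\label{prop:hw}
For $h\ge0$, we have $\tf(\beta,h)=\tf(\beta,0)$ if and only if $h\le h_w$.
\end{proposition}

Our answers involve three quantities of the model without a wall. Two of them are the spike constants
$$\alpha_1=\lim_{n\to\infty}e^{4\beta n}\bP(\phi(0)\ge n),\qquad \alpha_2=\lim_{n\to\infty}e^{6\beta n}\bP(\phi(0)\ge n,\ \phi(e_1)\ge n).$$
The third is the step free energy $\tau$, that is, the cost per unit length of a step of height one (Lemma~\ref{lem:tau}). We will prove that $\alpha_1,\alpha_2\in(0,\infty)$ and that $\tau$ is a norm. Put
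$$p_1=1-e^{h-h_w},\qquad p_2=\frac{e^{-6\beta}-e^{-8\beta}}{1-e^{-8\beta}},$$
\begin{equation}\label{eq:lambda}
f_k=\alpha_1p_1e^{-4\beta k}+2\alpha_2p_2e^{-6\beta k},\qquad \lambda_k=N(f_{k-1}-f_k).
\end{equation}
Note that $e^{4\beta}\le\lambda_k/\lambda_{k+1}\le e^{6\beta}$ for $h\le h_w$. Let $\tau_0=\tau(e_1)$, and define the Wulff shape and the threshold
$$\cW=\{z\in\R^2:z\cdot v\le\tau(v)\ \forall v\},\qquad\lambda_c=2\tau_0+|\cW|^{1/2}.$$
For $\lambda\ge\lambda_c$, let $Q_\lambda$ be the union of all translates of $\lambda^{-1}\cW$ contained in $Q=[0,1]^2$. For $\lambda<\lambda_c$, let $Q_\lambda=\emptyset$. The typical height and the limiting profile are
$$H=\max\{k:\lambda_k\ge\lambda_c\},\qquad u_N(x)=|\{k\ge1:x/N\in Q_{\lambda_k}\}|.$$
Uniformly in $h\in[0,h_w]$,
\begin{equation}\label{eq:H}
H=\frac1{4\beta}\log\left(N(h_w-h)+N^{2/3}\right)+O(1).
\end{equation}
For $\eps\in(0,1)$ let $H^\pm=\max\{k:(1\pm\eps)\lambda_k\ge\lambda_c\}$. When $\eps$ is small, $H^+-H^-\in\{0,1\}$. We call the pair $(N,h)$ \emph{$\eps$-regular} if $H^+=H^-$.

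\begin{theorem}[Typical height]\label{th:height}
There is $C=C(\beta)$ with the following property. For all $\eps\in(0,1)$ and $m\ge1$ there is $c>0$ such that, for all large $N$ and all $h\in[0,h_w]$, with $\bbP_N^h$-probability at least $1-e^{-cN}$:
\begin{enumerate}[(i)]
\item at most $Ce^{-4\beta m}N^2$ sites of $\Lambda_N$ satisfy $|\phi(x)-H|\ge m$;
\item at least $(\varrho-\eps)N^2$ sites satisfy $H^-\le\phi(x)\le H^+$, where $\varrho=|Q_{\lambda_c}|\,\bP(\phi(0)=0)$.
\end{enumerate}
The constant $\varrho$ is positive, and it tends to $1$ as $\beta\to\infty$.
\end{theorem}

For a bounded local function $F$ and $g\in C(Q)$, define
$$\Xi_N=\frac1{N^2}\sum_{x\in\Lambda_N}g(x/N)\Big(F\big(\phi(x+\cdot)-u_N(x)\big)-\bE[F]\Big).$$

\begin{theorem}[Limit shape]\label{th:shape}
Let $F$ be bounded, local and increasing. Let $g\in C(Q)$ and $\eps\in(0,1)$. The following hold uniformly over $\eps$-regular pairs $(N,h)$ with $h\in[0,h_w]$.
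\begin{enumerate}[(i)]
\item There is $c>0$ such that $\bbP_N^h(|\Xi_N|>\eps)\le e^{-cN}$ for all large $N$.
\item Suppose that the ball of radius $\eps N$ around $x$ lies in $\Lambda_N$ and that $u_N$ is constant on it. Then $\bbE_N^h[F(\phi(x+\cdot)-u_N(x))]\to\bE[F]$ as $N\to\infty$.
\end{enumerate}
\end{theorem}

The indicator of any finite pattern is a linear combination of such functions $F$. Thus the surface looks locally like $u_N$ plus a sample of $\bP$. In particular, for regular pairs the height at the center, minus $H$, converges in law to the height at the origin under $\bP$. It also follows that the exponent $4\beta$ in Theorem~\ref{th:height}(i) is optimal.

For fixed $h<h_w$ we get
$$H=\Big\lfloor\frac{\log N}{4\beta}-\gamma(h)+o(1)\Big\rfloor,\qquad\gamma(h)=\frac1{4\beta}\log\frac{\lambda_c}{\alpha_1(e^{4\beta}-1)(1-e^{h-h_w})}.$$
So Theorem~\ref{th:height}(ii) gives concentration on two consecutive heights for every $h$. It confirms the conjecture of \cite{FY} with $c(h)=\lfloor\gamma(h)\rfloor$ whenever $\gamma(h)\notin\Z$.

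\subsection{Behavior at criticality}
At $h=h_w$ our formula reads
$$H=\Big\lfloor\frac1{6\beta}\log\frac{2\alpha_2p_2(e^{6\beta}-1)N}{\lambda_c}\Big\rfloor.$$
This locates the values of $N$ at which the height in Theorem~\ref{th:CGL} jumps, and it holds for all $\beta>\beta_R$. By \eqref{eq:H}, the crossover between the two regimes takes place at $h_w-h\asymp N^{-1/3}$.

Our last result proves the bound on isolated zeros conjectured in \cite{FY} and shows that it is sharp. Let $q_1(\phi)$ be the set of zeros in $\Lambda_N$ that have no neighboring zero in $\Lambda_N$.

\begin{theorem}\label{th:zeros}
There are $c,C>0$ such that, for all large $N$,
$$\bbP_N^{h_w}\Big(cN^{4/3}\le|q_1(\phi)|\le|\phi^{-1}(0)\cap\Lambda_N|\le CN^{4/3}\Big)\ge1-e^{-cN}.$$
\end{theorem}

\subsection{Heuristics and open problems}
A plateau at height $k$ loses free energy $f_k$ per site, through the spikes of width one and two that reach the wall. Raising a region $NE$ from height $k-1$ to height $k$ therefore gains $N\lambda_k|E|$. It costs $N$ times the $\tau$-perimeter of $E$. The best region is $Q_{\lambda_k}$.

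Several questions are left open. Theorem~\ref{th:shape} determines the plateaus up to sets of small area. It does not give Hausdorff convergence of the level lines, and it does not decide whether the top plateau is present for non-regular pairs. For $h=0$ and large $\beta$, the results of \cite{CLMST16,CL} are finer in these respects. We do not treat the height for $h>h_w$, nor the rough phase $\beta\le\beta_R$.

\subsection{Outline of the paper}
Section~\ref{sec:lines} proves inequalities for level lines that replace the cluster expansion. The main ones are Lemmas~\ref{lem:shift} and~\ref{lem:remove}. Section~\ref{sec:spikes} treats spikes and proves Proposition~\ref{prop:hw}. Section~\ref{sec:var} solves the variational problem. Section~\ref{sec:raised} proves the limit shape for boundary conditions close to $H$. Section~\ref{sec:zero} returns to zero boundary conditions and proves the three theorems.

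Several ingredients come from earlier work. The dual spin model appears in \cite{FS}, and Ginibre's inequality is applied to height functions in \cite{EL}. The edge variables of Section~\ref{sec:clusters} are a form of the cluster representations in \cite{She,LO}, and the sets $V_k$ there are analogues of first passage sets \cite{ALS}. Lemma~\ref{lem:remove} plays the role of the random-line inequalities for the Ising model \cite{PV}. Level lines are decoupled by FKG in \cite{CMT}. Our rewriting of the wall is Lacoin's \cite{Lac1}, and the coarse-graining follows the $L^1$ approach to the Wulff construction \cite{BIV}.

\section{Level lines in the rigid phase}\label{sec:lines}

We write $r=e^{-\beta}$ and measure distances in the supremum norm. A finite set $V\subset\Z^2$ is \emph{hole-free} if $V^c$ is connected. Constants $c,C>0$ may change from line to line.

\subsection{Correlation inequalities}
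The measures $\bP_V^\zeta$ and $\bbP_V^{\zeta,h}$ satisfy the FKG lattice condition. They are therefore positively associated and stochastically increasing in $\zeta$. In particular, $\bbP_V^{0,h}$ increases with $V$. The four functions theorem gives
\begin{equation}\label{eq:super}
Z^\zeta Z^{\zeta'}\le Z^{\zeta\vee\zeta'}Z^{\zeta\wedge\zeta'}
\end{equation}
for SOS partition functions on any finite graph, also when $r$ depends on the edge.

\begin{lemma}\label{lem:gin}
Consider a finite connected graph with a root $o$, oriented edges, weights $r_e\in[0,1)$ and integers $a_e$. Let $Z(a)=\sum_{\phi:\,\phi(o)=0}\prod_er_e^{|\nabla_e\phi+a_e|}$. Then $Z(a)/Z(0)$ is at most $1$ and is nondecreasing in each $r_e$.
\end{lemma}

\begin{proof}
The numbers $r^{|k|}$ are the Fourier coefficients of the Poisson kernel
$$\mathsf p_r(\theta)=\frac{1-r^2}{1-2r\cos\theta+r^2}=(1-r^2)\exp\Big(2\sum_{j\ge1}\frac{r^j}j\cos j\theta\Big).$$
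By Poisson summation, $Z(a)/Z(0)=\langle\cos\sum_ea_e\theta_e\rangle$. Here $\theta$ ranges over the torus of divergence-free $\R/2\pi\Z$-valued flows, with density proportional to $\prod_e\mathsf p_{r_e}(\theta_e)$. The logarithm of this density is, up to a constant, a nonnegative combination of real parts of characters, with coefficients increasing in the $r_e$. For such measures, Ginibre's inequality \cite{Gin} states that real parts of characters are nonnegatively correlated. Differentiating in $r_e$ proves the claim.
\end{proof}

Let $S\subset\Z^2$ have finite complement, and let $s:S\to\Z$ be constant outside a finite set. Define
$$Z(S,s)=\sum_{\phi:\,\phi|_S=s}\ \prod_er^{|\nabla_e\phi|},\qquad\Gamma(S,s)=\frac{Z(S,s)}{Z(S,0)},$$
where the product is over all edges of $\Z^2$. If $S'\subset S$ also has finite complement, then
\begin{equation}\label{eq:Gamma}
\Gamma(S,s)\le\Gamma(S',s|_{S'})\le1,\qquad\Gamma(S,s)\le\prod_{k\in\Z}\Gamma(S,\ind_{\{s\ge k\}}).
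\end{equation}
For the first inequality, pin each site of $S\setminus S'$ by an extra edge to the root, and let the weight of this edge increase from $0$ to $1$. For the last, \eqref{eq:super} and $Z(S,k)=Z(S,0)$ give $\Gamma(S,s)\le\Gamma(S,s\vee k)\Gamma(S,s\wedge k)$, which we iterate. We refer to the first inequality as \emph{unpinning}.

By $\Gamma\le1$, the most likely value of $\phi$ on a finite set under $\bP_V$ is $0$. Rigidity then gives
\begin{equation}\label{eq:mode}
\bP_V(\phi(x)=\phi(y)=0)\ge c\qquad\text{for all }V,x,y.
\end{equation}

\subsection{The step free energy}
For a rectangle of sites $R$, let $\partial R$ be its outer vertex boundary, and let $R^*$ be the graph formed by the edges dual to $\sE(R)$. The flows in Lemma~\ref{lem:gin} are then the gradients of angles $(\vartheta_a)_{a\in R^*}$. Put $G_R(a,b)=\langle\cos(\vartheta_a-\vartheta_b)\rangle$.

For distinct $a,b$ on the outer cycle of $R^*$, let $U_{ab}\subset\partial R$ be the arc that lies to the left of the paths from $a$ to $b$. Then
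\begin{equation}\label{eq:G}
G_R(a,b)=Z_R^{\ind_{U_{ab}}}/Z_R^0.
\end{equation}

\begin{lemma}\label{lem:tau}
There is a seminorm $\tau$ on $\R^2$, invariant under the lattice symmetries, such that $G_R(a,b)\le e^{-\tau(b-a)}$ for all $R,a,b$. If $R$ is a square of side $t$, then $G_R(a,b)\ge e^{-\tau(b-a)-o(t)}$ uniformly in $a,b\in R^*$.
\end{lemma}

\begin{proof}
By Ginibre's inequality, $G_R$ increases with $R$ to a limit $G$, and $G_R(a,b)\ge r$ for neighbors $a,b$. We claim that $G_R(a,a')\ge G_R(a,b)G_R(b,a')$. Fix $\vartheta_b=0$ and take angles in $[-\pi,\pi]$. Since $\mathsf p_r$ is an increasing function of the cosine, the signs of the angles form a ferromagnetic Ising model given their absolute values. Hence $\langle\sin\vartheta_a\sin\vartheta_{a'}\rangle\ge0$. Ginibre's inequality gives $\langle\cos\vartheta_a\cos\vartheta_{a'}\rangle\ge G_R(a,b)G_R(b,a')$, and the claim follows by adding.

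By subadditivity, $\tau(v)=-\lim_kk^{-1}\log G(a,a+kv)$ exists for $v\in\Z^2$. It extends to a seminorm and satisfies the upper bound.

For the lower bound, fix $\delta>0$ and finitely many $v\in\Z^2$ with $\delta$-dense directions such that $G(a,a+v)\ge e^{-\tau(v)-\delta|v|}$. Far from $\partial R$ the same bound holds for $G_R$, with $2\delta$ in place of $\delta$. We can join $a$ to $b$ by $O(\delta t)$ unit steps and by steps equal to one of these $v$, the latter staying at distance $\delta t$ from $\partial R$. Apply the claim along this path, and let $\delta\to0$.
\end{proof}

By symmetry, $\tau_0|v|_\infty\le\tau(v)\le\tau_0|v|_1$. For a polygon $P$, let $\Per(P)$ be the sum of $\tau$ over its sides.

\begin{lemma}\label{lem:polygon}
Fix a convex polygon $P$ and $\delta>0$. Let $U$ be the set of sites of $NP$ at distance at least $\delta N$ from its boundary. Uniformly over finite sets $V$ that contain all sites within distance $\delta N$ of $NP$,
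$$\Gamma(U\cup V^c,\ind_U)\ge e^{-N\Per(P)-o(N)}.$$
\end{lemma}

\begin{proof}
Cover $\partial P$, except for a part of length $\delta'$, by finitely many disjoint closed axis-parallel squares of side less than $\delta$. Choose each square centered on a side of $P$ and meeting no other side. Pin $\phi$ to $\ind_{NP}$ outside the dilated squares; by \eqref{eq:Gamma} this can only decrease the ratio. What remains is at least $r^{C\delta'N}$ times a product of ratios \eqref{eq:G}, one for each square. Apply Lemma~\ref{lem:tau} and let $\delta'\to0$.
\end{proof}

\subsection{Clusters}\label{sec:clusters}
Given $\phi\sim\bP_V^\zeta$, let $(\xi_e)_{e\in\sE(V)}$ be independent, with $\xi_e\ge j$ having probability $r^{2j}$ for $j\ge0$. Put $\xi_e=0$ on all other edges. For $e=xy$ let $M_e=\phi(x)\vee\phi(y)+\xi_e$. We say that $e$ \emph{touches} $k$ if $\phi(x)\wedge\phi(y)-\xi_e\le k\le M_e$. For $e\in\sE(V)$,
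\begin{equation}\label{eq:touch}
r^{|\phi(x)-\phi(y)|}\,\bP_V^\zeta(e\text{ touches }k\mid\phi)=r^{|\phi(x)-k|+|\phi(y)-k|}.
\end{equation}
So an edge that touches $k$ acts on both of its endpoints as a boundary condition $k$.

The \emph{$k$-clusters} are the components formed by the edges that do not touch $k$. Each of them is a single site at height $k$, or lies in $\{\phi>k\}$, or lies in $\{\phi<k\}$. By \eqref{eq:touch}, reflecting $\phi$ about $k$ on a $k$-cluster contained in $V$ preserves the joint weight of $\phi$ and the set of edges touching $k$. Hence, for $x\ne y$,
\begin{equation}\label{eq:reflect}
\begin{split}
\bP_V(x,y\text{ lie in the same $0$-cluster})&=\bE_V[\sgn\phi(x)\sgn\phi(y)],\\
\bP_V(\text{the $(-1)$-cluster of $x$ meets }V^c)&=\bE_V[\sgn(\phi(x)+1)]\ge\bP_V(\phi(x)=0).
\end{split}
\end{equation}

Let $V$ be hole-free, with boundary condition $0$. For $k\ge1$, let $V_k$ be the set of sites not joined to $V^c$ by edges with $M_e<k$. These sets are hole-free, they decrease with $k$, and $\{\phi\ge k\}\subset V_k$. They have the following \emph{Markov property}: given $V_k$ and the variables on the sites and edges inside $V_k^c$, the pair $(\phi,M)$ on $V_k$ and $\sE(V_k)$ has the law with boundary condition $k$. Indeed, the only constraint on an edge $xy$ with $x\notin V_k$ and $y\in V_k$ is $M_e\ge k$. Its weight is $(1-r^2)r^{2M_e-\phi(x)-\phi(y)}$, so replacing $\phi(x)$ by $k$ changes it by a constant factor.

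The next lemma compares a surface with several plateaus to a flat one. Let $S\supset V^c$, and let $s:S\to\Z$ equal $n$ on $V^c$. Let $Y_k$ be the union of the $k$-clusters of the sites in $s^{-1}(k)$. When the sets $Y_k$ are pairwise disjoint and non-adjacent, put $Y=\bigcup_kY_k$ and define $\eta=k$ on $Y_k$. In that case let $\omega$ record the sets $Y_k$, the values of $\phi-\eta$ on $Y$, and the values of $\xi$ on the edges inside $Y$.

\begin{lemma}\label{lem:shift}
Under $\bP_V^n$, given $\omega$, the field on $Y^c$ has law $\bP_{Y^c}^\eta$. Moreover,
$$\bP_V^n(\omega)=\Gamma(Y,\eta)\,\bP_V(\omega').$$
Here $\omega'$ is the event that, for each $k$, the $0$-clusters of the sites in $s^{-1}(k)$ have union $Y_k$, and that $\phi$ and $\xi$ take the recorded values in $Y$. The events $\omega'$ are pairwise disjoint.
\end{lemma}

\begin{proof}
The record equals $\omega$ exactly when the variables in $Y$ have the prescribed values and every edge leaving $Y_k$ touches $k$. By \eqref{eq:touch}, this event has weight $w\,Z(Y,\eta)$. The factor $w$ collects the edges inside $Y$ and the terms $r^{|\phi(x)-\eta(x)|}$ from the edges leaving $Y$. It depends only on $\phi-\eta$ and $\xi$. For the same reason $\omega'$ has weight $w\,Z(Y,0)$. Finally, $Z_V^n=Z_V^0$.
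\end{proof}

Suppose that $U\subset U'\subset V$, with $U'$ not adjacent to $V^c$. Let $\mathcal C_k$ be the event that all $k$-clusters meeting $U$ lie in $U'$. Take $S=U\cup V^c$ and $s=\ind_U$ in the lemma, and unpin. For any event $\mathcal F$ depending on the variables in $U$, we obtain
\begin{equation}\label{eq:lift}
\bP_V\big((\phi-1,\xi)\in\mathcal F,\ \mathcal C_1\big)\ge\Gamma(U'\cup V^c,\ind_{U'})\,\bP_V(\mathcal F\cap\mathcal C_0).
\end{equation}
Note that $\mathcal C_1$ implies $U\subset V_1$.

The next statement is the only place where the decay in Theorem~\ref{th:lam} is used. For its analogue in the XY and Villain models, see \cite{Lam2}.

\begin{proposition}\label{prop:tau}
We have $\tau_0>0$.
\end{proposition}

\begin{proof}
Suppose that $\tau=0$. Take $U=\llbracket-t,t\rrbracket^2$ and $U'=\llbracket-2t,2t\rrbracket^2$, and let $V\uparrow\Z^2$. Let $\mathcal F$ be the event that the origin is joined inside $U$ to distance $t$ by edges that do not touch $-1$. By \eqref{eq:reflect} and \eqref{eq:mode}, $\bP_V(\mathcal F)\ge c$. By \eqref{eq:reflect} and Theorem~\ref{th:lam}, $\limsup_V\bP_V(\mathcal C_0^c)\le Ce^{-ct}$. Lemma~\ref{lem:polygon} and \eqref{eq:lift} now show that the $0$-cluster of the origin reaches distance $t$ with probability at least $e^{-o(t)}$. This contradicts Theorem~\ref{th:lam}.
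\end{proof}

\subsection{Removing a level line}
A \emph{$k$-line} is a directed self-avoiding dual path such that every edge it crosses touches $k$ and has its right-hand endpoint at height less than $k$. A path with $\{\phi\ge k\}$ on its left and $\{\phi<k\}$ on its right is an example.

\begin{lemma}\label{lem:remove}
Let $R$ be a rectangle whose edges have weights $r_e\in[0,r]$, also used in the law of $\xi_e$. Let $a\ne b$ lie on the outer cycle of $R^*$. For any boundary condition $\zeta$ and any $k$,
$$Z_R^\zeta\;\bP_R^\zeta(\text{there is a $k$-line from $a$ to $b$ in $R^*$})\le e^{-\tau(b-a)}Z_R^{\zeta-\ind_{U_{ab}}}.$$
\end{lemma}

\begin{proof}
We may take $k=1$ and, by continuity, all $r_e>0$. We work in the graph $(R\cup\partial R,\sE(R))$ and write $U=U_{ab}$. Let $Y$ consist of $U$ and the sites joined to $U$ by edges with $M_e\le0$. Let $X$ consist of $\partial R\setminus U$, the sites joined to it by a path on which $\phi\ge1$, and the neighbors of the latter sites. If the line exists, then $Y$ lies on its left and $X$ on its right. It therefore suffices to bound the weight of $\{X\cap Y=\emptyset\}$.

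Fix disjoint $X$ and $Y$, the heights on $X\cup Y$, and the values of $\xi$ inside $Y$. The only remaining constraint is that $M_e\ge1$ for every edge $e=yz$ with $y\in Y$ and $z\notin Y$. By \eqref{eq:touch}, such an edge has weight
$$r_e^{(1-\phi(y))_+}\;r_e^{|\phi(y)\vee1-\phi(z)|}.$$
Also, every site of $X$ with a neighbor outside $X$ has height at most $0$. So our data have weight $w\,Z'(\eta)$. Here $Z'$ is the partition function of the edges that lie neither inside $X$ nor inside $Y$, with boundary condition $\eta=\phi\vee1$ on $Y$ and $\eta=\phi\wedge0$ on $X$. The factor $w$ collects the other terms.

Apply \eqref{eq:super} to the pair $\eta$, $(\eta-\ind_Y)_+$, and then to the pair $\eta_+$, $1$. Since $Z'$ is unchanged by adding a constant to the boundary condition, we get
$$\frac{Z'(\eta)}{Z'(\eta-\ind_Y)}\le\frac{Z'(\eta_+)}{Z'(\eta_+-\ind_Y)}\le\frac{Z'(\ind_Y)}{Z'(0)}.$$
By Lemma~\ref{lem:gin}, the last ratio increases when we unpin $(X\cup Y)\cap R$ and raise all weights to $r$. It is therefore at most $G_R(a,b)\le e^{-\tau(b-a)}$.

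Now consider the model with boundary condition $\zeta-\ind_U$. Define $X$ as before, but define $Y$ using the edges with $M_e\le-1$. In this model, $w\,Z'(\eta-\ind_Y)$ is the weight of finding the same data with the heights on $Y$ lowered by one. These events are disjoint for distinct data. Summing over the data proves the lemma.
\end{proof}

For a boundary condition $\zeta$ on $\partial R$, let $\nabla_R\zeta=\sum_{e\in\sE(R)}(\nabla_e\phi)\,\vec e\in\Z^2$, where $\phi$ is any extension of $\zeta$ to $R$. The sum telescopes, so the extension does not matter.

\begin{corollary}\label{cor:lines}
\begin{enumerate}[(i)]
\item Let $V$ be hole-free and $t\ge1$. Let $z_1,\dots,z_M$ be dual vertices at mutual distances greater than $3t$, and let $k_1,\dots,k_M\in\Z$. Then
$$\bP_V(\text{for each $i$, a $k_i$-line goes from $z_i$ to distance $t$})\le(Ct^2e^{-\tau_0t})^M.$$
\item If $\zeta$ has total variation $2q$ around $\partial R$, then $Z_R^\zeta/Z_R^0\le q!\,e^{-\tau(\nabla_R\zeta)}$.
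\end{enumerate}
\end{corollary}

\begin{proof}
(i) The $i$-th line contains a path that crosses, in the short direction, one of four $t\times2t$ dual rectangles within distance $t$ of $z_i$. Fix these rectangles $R_i^*$ and the endpoints $a_i,b_i$ of the crossings; there are at most $(Ct^2)^M$ choices. Since $V^c$ is connected, $\bP_V$ is the SOS measure in a large box with $r_e=r$ on $\sE(V)$ and $r_e=0$ elsewhere. Fix the heights outside the $R_i$, apply Lemma~\ref{lem:remove} in each $R_i$, and then sum over the fixed heights. This bounds the probability by $e^{-\tau_0tM}Z(a)/Z(0)$, where $a_e=\pm1$ on the edges between $U_{a_ib_i}$ and $R_i$, and $a_e=0$ elsewhere. By Lemma~\ref{lem:gin}, $Z(a)\le Z(0)$.

(ii) Let $q\ge1$, and choose $k$ such that $\ind_{\{\zeta\ge k\}}$ is not constant. Orient the dual edges between $\{\phi\ge k\}$ and $\{\phi<k\}$ so that the former set is on the left. They form a flow whose sources and sinks are the jumps of $\ind_{\{\zeta\ge k\}}$. A fixed source $a$ is joined by a $k$-line to one of at most $q$ sinks $b$. Hence $Z_R^\zeta\le\sum_be^{-\tau(b-a)}Z_R^{\zeta-\ind_{U_{ab}}}$. The boundary condition $\zeta-\ind_{U_{ab}}$ has total variation $2(q-1)$, and $\nabla_R\ind_{U_{ab}}$ is $b-a$ rotated by a right angle. We conclude by induction and the triangle inequality.
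\end{proof}

\section{Proposition \ref{prop:hw}: spikes and the wetting point}\label{sec:spikes}

\subsection{Spikes}

\begin{proposition}\label{prop:spikes}
The following hold uniformly over hole-free sets $V$.
\begin{enumerate}[(i)]
\item The component of $x$ in $V_1$ has diameter at least $t$ with $\bP_V$-probability at most $Ce^{-ct}$. The same holds for the $0$-cluster of $x$.
\item For $|S|=1,2,3$, the probability $\bP_V(\phi\ge n\text{ on }S)$ is at most $Cr^{4n}$, $Cr^{6n}$, $Cr^{7n}$ respectively.
\item Let $S$ be a site or an edge, and let $b=4$ or $b=6$ respectively. Then $r^{-bn}\bP_V(\phi\ge n\text{ on }S)$ converges to $\alpha_{|S|}\in(0,\infty)$ as $n$ and $\operatorname{dist}(S,V^c)$ tend to infinity, in any manner.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) A component of $V_1$ is connected and hole-free, so its boundary is a simple dual loop. Traversed counterclockwise, this loop is a closed $1$-line. Apply Corollary~\ref{cor:lines}(i) with $M=1$, and sum over the diameter and a starting point. Positive $0$-clusters lie in $V_1$, and negative ones are handled by symmetry.

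(ii) Let $D_k$ be the union of the components of $V_k$ that meet $S$. By the Markov property, $(D_k)$ is a decreasing Markov chain. If $\phi\ge n$ on $S$, then $|D_n|\ge|S|$.

By (i) there is a constant $\kappa$ such that, from any state, the chain moves to a set of at most $\kappa$ sites with probability at least $1-r^8$. It stays at a nonempty state $D$ exactly when all boundary edges of $D$ touch the next level. By \eqref{eq:touch}, this has probability $r^{b(D)}$, where $b(D)$ is the number of these edges. We have $b(D)=4$ if $|D|=1$, $b(D)\ge6$ if $|D|=2$, and $b(D)\ge8$ otherwise.

So the time spent with $|D_k|\ge3$ is dominated by a sum of $\kappa+1$ independent geometric variables of ratio $r^8$. The times spent with $|D_k|=2$ and $|D_k|=1$ are dominated by one further independent geometric variable each, of ratios $r^6$ and $r^4$. The three bounds follow.

(iii) Consider $r^{-bn}\bP_V(\phi\ge n\text{ on }S)/\bP_V(\phi=0\text{ on }S)$. It increases with $n$, because raising $\phi$ by one on $S$ changes the weight by a factor of at least $r^b$. It increases with $V$ by \eqref{eq:Gamma}. It is at least $1$, and it is bounded by (ii) and \eqref{eq:mode}. So it has a joint limit in $(0,\infty)$. The denominator converges to a positive limit as well.
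\end{proof}

\subsection{The wall as a weight}
For a finite set $A$, let $Z_A^+=Z_A^0\,\bP_A(\phi\ge0)$ and $\Psi(A)=e^{h|A|}/Z_A^+$. Given a field $\phi$ on $V$, we write $A=\{x\in V:\phi(x)\le0\}$ and $\Psi=\Psi(A)$. We use the following observation of Lacoin \cite[Lemma 3.1]{Lac1}, which is proved by summing over the negative part of $\phi$. For $n\ge0$, under
$$\widetilde\bbP_V^n=\frac{\Psi}{\bE_V^n[\Psi]}\,\bP_V^n,$$
the field $\phi\vee0$ has law $\bbP_V^{n,h}$. Moreover, $\bE_V^n[\Psi]$ is the ratio of the partition functions with and without the wall.

For disjoint $A,B$ we have $Z^+_{A\cup B}\ge Z_A^+Z_B^+$, with equality if $A$ and $B$ are not adjacent. Summing geometric series gives $\Psi(A)=1-p_1$ for a site and $\Psi(A)=(1-p_1)^2(1-p_2)$ for an edge. Put $p_3=1$. For $h\le h_w$ it follows that
\begin{equation}\label{eq:Psi}
\prod_Sw_S\le\Psi(A)\le1,\qquad w_S=1-p_{|S|}\ind_{\{S\subset A\}},
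\end{equation}
where $S$ ranges over the connected subsets of $V$ with at most three sites. Each $w_S$ is an increasing function of $\phi$. So is $\Psi$, and $\Psi(A)\le\prod_i\Psi(A\cap B_i)$ for disjoint sets $B_i$.

\subsection{Proof of Proposition \ref{prop:hw}}
Changing the boundary condition to a fixed $n$ does not affect the free energy. So for every $n$, the limit of $N^{-2}\log\bE^n_{\Lambda_N}[\Psi]$ equals $\tf(\beta,h)$ minus the free energy without a wall.

Let $h\le h_w$. By \eqref{eq:Psi}, FKG and Proposition~\ref{prop:spikes}(ii), this limit lies in $[-Cr^{4n},0]$ for all large $n$. Hence it is zero.

Let $h>h_w$, and let $e(A)$ be the number of edges inside $A$. Keeping only a spanning tree shows that $\log Z_B^+\le C|B|$ for connected $B$. Hence $\log\Psi(A)\ge(h-h_w)|A|-Ce(A)$. By Jensen's inequality and Proposition~\ref{prop:spikes}, the limit is at least $c(h-h_w)r^{4n}-Cr^{6n}$. This is positive for large $n$. \qed

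\section{The variational problem}\label{sec:var}

For measurable $E\subset Q$, let
$$\Per(E)=\sup\Big\{\int_E\dv\chi:\chi\in C^1_c(\R^2;\cW)\Big\},\qquad\cE_\lambda(E)=\Per(E)-\lambda|E|.$$
For polygons this agrees with our earlier definition. We use the following standard facts. The perimeter is lower semicontinuous in $L^1$ and submodular, and its sublevel sets are compact. It satisfies Wulff's inequality $\Per(E)\ge2\sqrt{|\cW||E|}$. It is additive over the indecomposable components of $E$ \cite{ACMM}. Finally, taking the convex hull of an indecomposable planar set does not increase it, since $\tau$ is a mixture of seminorms $v\mapsto|v\cdot z|$ and the projections of such a set are intervals.

The next lemma is essentially known \cite{SS,KN}. We include a proof because we have no information on the regularity of $\cW$.

\begin{lemma}\label{lem:var}
For $\lambda\ne\lambda_c$, the set $Q_\lambda$ is the unique minimizer of $\cE_\lambda$, up to null sets.
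\end{lemma}

\begin{proof}
Let $\Delta=4\tau_0^2-|\cW|$. By symmetry, $\cW$ contains $\pm\tau_0e_1$ and $\pm\tau_0e_2$, and it lies in $B_0=[-\tau_0,\tau_0]^2$. Hence $0\le\Delta\le|\cW|$. For $\lambda\ge\lambda_c$, a direct computation gives $|Q_\lambda|=1-\Delta/\lambda^2$ and $\cE_\lambda(Q_\lambda)=4\tau_0-\lambda-\Delta/\lambda$. The latter vanishes at $\lambda_c$.

Suppose that two convex bodies have the same axis-parallel bounding rectangle. Comparing vertical sections shows that the area of their Minkowski average is at least the average of their areas. Equality forces their upper boundaries, and their lower boundaries, to have equal slopes almost everywhere, so that the bodies coincide. Now let $K\subset Q$ be a convex body with bounding rectangle $B$, of sides $a$ and $b$. Apply this remark to $K+tB_0$ and $B+t\cW$, and expand in mixed areas. For every $t>0$ we get
\begin{equation}\label{eq:mixed}
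t\Per(K)-|K|\ge|\cW|t^2-(a-2\tau_0t)(b-2\tau_0t),
\end{equation}
with equality only if $K+tB_0=B+t\cW$.

Take $t=1/\lambda_c$. If $a,b>2\tau_0t$, the right-hand side is nonnegative. Otherwise $\lambda_c|K|\le2\tau_0\max(a,b)\le\Per(K)$. Passing to components and their convex hulls, we obtain $\Per(E)\ge\lambda_c|E|$ for all $E\subset Q$. This settles the case $\lambda<\lambda_c$.

Let $\lambda>\lambda_c$, and let $E$ be a minimizer. Submodularity and the last inequality give
$$\cE_\lambda(E\cup Q_{\lambda_c})\le\cE_\lambda(E)-(\lambda-\lambda_c)|Q_{\lambda_c}\setminus E|.$$
So some component $E_1$ of $E$ contains $Q_{\lambda_c}$, and its convex hull $K$ has $a=b=1$. Optimize \eqref{eq:mixed} in $t$, and apply Wulff's inequality to $E\setminus E_1$. This gives
$$\Per(E)\ge4\tau_0-2\sqrt{\Delta(1-|E_1|)}+2\sqrt{|\cW||E\setminus E_1|}\ge4\tau_0-2\sqrt{\Delta(1-|E|)}.$$
Hence $\cE_\lambda(E)\ge\cE_\lambda(Q_\lambda)+\big(\sqrt{\lambda(1-|E|)}-\sqrt{\Delta/\lambda}\big)^2$. Since $E$ is a minimizer, all these inequalities are equalities. This forces $1-|E|=\Delta/\lambda^2$, then $E=E_1$, and then $E=K$. Equality in \eqref{eq:mixed} at $t=1/\lambda$ gives $K+tB_0=Q+t\cW=Q_\lambda+tB_0$. Therefore $K=Q_\lambda$.
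\end{proof}

By compactness and lower semicontinuity, for every compact set $J\subset(0,\infty)\setminus\{\lambda_c\}$ and every $\delta>0$,
\begin{equation}\label{eq:gap}
I(J,\delta):=\inf\big\{\cE_\lambda(E)-\cE_\lambda(Q_\lambda):\lambda\in J,\ |E\triangle Q_\lambda|\ge\delta\big\}>0.
\end{equation}

\section{The limit shape with raised boundary conditions}\label{sec:raised}

In this section we prove the following statement. It is important that $c$ does not depend on $m$.

\begin{proposition}\label{prop:raised}
Let $F,g,\eps$ be as in Theorem~\ref{th:shape}. There are $c>0$ and $m_0$ such that, for each $m\ge m_0$, all sufficiently large $N$ and all $h\in[0,h_w]$ with $(N,h)$ $\eps$-regular,
$$\bbP^{H-m,h}_{\Lambda_N}(|\Xi_N|>\eps)\le e^{-cN}.$$
\end{proposition}

We fix $m$ and write $n=H-m$, $\Lambda=\Lambda_N$, $\bP^n=\bP^n_\Lambda$ and $\widetilde\bbP=\widetilde\bbP_\Lambda^n$. It is enough to argue along sequences of pairs $(N,h)$. After passing to a subsequence, we may assume that
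$$\lambda_{n+j}\to\mu_j\in(0,\infty)\setminus\{\lambda_c\}\qquad\text{for every }j\ge1.$$
Then $Nf_n\to\sum_j\mu_j<\infty$. In particular, $r^{6n}=O(1/N)$.

\subsection{Lower bound on the partition function}

\begin{lemma}\label{lem:lower}
We have $\liminf N^{-1}\log\bE^n[\Psi]\ge-\sum_{j\ge1}\big(\mu_j+\cE_{\mu_j}(Q_{\mu_j})\big)$.
\end{lemma}

\begin{proof}
We have $\mu_j>\lambda_c$ exactly for $j\le m$. Choose convex polygons $Q=P_0\supset P_1\supset\dots\supset P_m$, each in the interior of the previous one, such that $P_j$ approximates $Q_{\mu_j}$ in area and perimeter for $j\ge1$. Fix a small $\delta>0$. For $1\le j\le m$, let $B_j$ be the set of sites of $NP_j$ at distance at least $2\delta N$ from its boundary. Put $B_0=\Lambda$ and $B_{m+1}=\emptyset$.

Let $\Pi_j=\prod_{S\subset B_j}w_S$, and let $a_j$ be the infimum of $\bE_V^{n+j}[\Pi_j]$ over hole-free $V\supset B_j$. Thus $a_{m+1}=1$, and $\bE^n[\Psi]\ge a_0$ by \eqref{eq:Psi}. For such a set $V$, FKG and the Markov property give
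$$\bE_V^{n+j}[\Pi_j]\ge\bP_V(B_{j+1}\subset V_1)\;a_{j+1}\prod_{S\subset B_j,\ S\not\subset B_{j+1}}\bE_V^{n+j}[w_S].$$

For $j<m$, the first factor is at least $e^{-N\Per(P_{j+1})-o(N)}$. This follows from \eqref{eq:lift}, Lemma~\ref{lem:polygon} and Proposition~\ref{prop:spikes}(i). For $j=m$ it equals $1$.

The product is at least $\exp(-f_{n+j}|B_j\setminus B_{j+1}|-o(N))$. Indeed, for the sites and edges at distance at least $\log N$ from $B_j^c$ we use Proposition~\ref{prop:spikes}(iii) and the symmetry $\phi\to-\phi$. By part (ii) of that proposition, the other sites and edges contribute $O(f_nN\log N)$ to the exponent, and the triples contribute $O(N^2r^{7n})$. Both terms are $o(N)$.

Multiply these bounds over $j$, and use
$$\sum_{j=0}^mf_{n+j}|B_j\setminus B_{j+1}|=N^2f_n-\frac1N\sum_{j=1}^m\lambda_{n+j}|B_j|.$$
Then let $N\to\infty$, $\delta\to0$ and $P_j\to Q_{\mu_j}$, in this order.
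\end{proof}

Since $\Psi\le1$, the lemma implies
\begin{equation}\label{eq:dens}
\widetilde\bbP\le e^{C_mN}\bP^n.
\end{equation}

\subsection{Coarse-graining}
Let $\ell=\lceil\log^2N\rceil$ and $L=\ell^2$. For each $k$, split the oriented boundary of $\{\phi\ge k\}$ into simple loops by a fixed rule. Call a loop, or a connected set of sites, \emph{large} if its diameter exceeds $\ell$.

Let $\mathcal G$ be a component of the set of sites at distance more than $1$ from all large loops. Then $\mathcal G$ cannot meet both a large component of $\{\phi\ge k\}$ and a large component of $\{\phi<k\}$. To see this, note that $\ind_{\{\phi\ge k\}}-\ind_{\{n\ge k\}}$ is the sum of the winding numbers of the loops of level $k$. A large component of either kind lies outside all the small loops of that level, and the winding numbers of the large loops are constant on $\mathcal G$. We give the sites of $\mathcal G$ the \emph{label}
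$$s=\max\{k:\mathcal G\text{ meets a large component of }\{\phi\ge k\}\}.$$
Then $\mathcal G$ meets no large component of $\{\phi>s\}$ or of $\{\phi<s\}$. If $\mathcal G$ meets $\Lambda^c$, its label is $n$. We put $s=n$ on all of $\Lambda^c$.

Tile $\Z^2$ by $\ell\times\ell$ blocks, and let $T$ be the union of the blocks within distance $10\ell$ of a large loop. By construction:
\begin{enumerate}[(a)]
\item for $x\notin T$, the $s(x)$-cluster of $x$ has diameter at most $\ell$;
\item two sites of $T^c\cup\Lambda^c$ at distance at most $3\ell$ have the same label.
\end{enumerate}
The \emph{profile} of $\phi$ is $\sigma=(T,s|_{T^c})$. For $j\ge1$ put $U_j=\{x\notin T:s(x)\ge n+j\}\subset\Lambda$.

For a constant $K$, let $\mathcal K$ be the event that $\max|\phi-n|\le N^2$ and that $T$ has at most $KN/\ell$ blocks. If $T$ has more blocks, then the large loops contain $\lceil cKN/\ell\rceil$ points at mutual distances greater than $3\ell$. Apply Corollary~\ref{cor:lines}(i) with $t=\lfloor\ell/2\rfloor$, and sum over the $O(N^4)$ positions and levels of each point. Together with Proposition~\ref{prop:spikes}(ii), this gives for large $N$
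\begin{equation}\label{eq:K}
\bP^n(\mathcal K^c)\le e^{-cKN},
\end{equation}
where $c$ depends only on $\beta$. On $\mathcal K$ the label is constant on each of the $O(N/\ell)$ components of $T^c$. Hence there are only $e^{O(N\log N/\ell)}=e^{o(N)}$ possible profiles. Moreover, each $U_j$ has $O(N)$ boundary edges. Below, $\sigma$ also denotes the event that $\mathcal K$ holds and the profile equals $\sigma$.

Given $T$, choose a translate $\cL$ of the grid $(L\Z\times\Z)\cup(\Z\times L\Z)$ such that
$$|\cL\cap T|\le2|T|/L=O(N/\ell).$$
This is possible by averaging. The components $R$ of $\cL^c$ are called \emph{cells}. A cell is \emph{clean} if $R\cup\partial R\subset\Lambda\setminus T$; it then has a single label $s_R$. Let $R^\circ$ be the set of sites of $R$ at distance at least $3\ell$ from $\cL$. The sets $R^\circ$ of the clean cells cover all but $o(N^2)$ sites of $\Lambda$.

\begin{lemma}\label{lem:upper}
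Fix $\chi_1,\dots,\chi_J\in C_c^1(\R^2;\cW)$. Uniformly over profiles $\sigma$ and over nonnegative functions $F_R$ of $\phi|_{R^\circ}$ indexed by the clean cells,
$$\bE^n\Big[\prod_RF_R;\ \sigma\Big]\le\exp\Big(-\frac1N\sum_{j=1}^J\sum_{x\in U_j}\dv\chi_j(x/N)+o(N)\Big)\prod_R\sup_D\bE_D^{s_R}[F_R].$$
The supremum is over hole-free $D\subset R$ that contain all sites of $R$ at distance more than $\ell$ from $\cL$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:shift} with $S=(\cL\setminus T)\cup\Lambda^c$ and the labels $s$. By (a) and (b), on the event $\sigma$ the sets $Y_k$ are disjoint, non-adjacent and within distance $\ell$ of $S$. Fix such a record $\omega$. Fix also the heights on $\cL\setminus Y\subset\cL\cap T$; on $\mathcal K$ there are $e^{o(N)}$ choices. These heights extend $\eta$ to a function $\zeta$ on $Y'=Y\cup\cL$.

Given this information, the cells are independent. In a clean cell, the field on $D=R\setminus Y$ has law $\bP_D^{s_R}$, and $D$ is of the form stated in the lemma. The information itself has probability
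$$\bP_\Lambda(\omega')\,\Gamma(Y,\eta)\,\frac{Z(Y',\zeta)}{Z(Y,\eta)}\le\bP_\Lambda(\omega')\,\Gamma(Y',\zeta).$$
Since $\sum_\omega\bP_\Lambda(\omega')\le1$, it remains to bound $\Gamma(Y',\zeta)$.

Let $\zeta_j=\ind_{\{\zeta\ge n+j\}}$. We use \eqref{eq:Gamma}, unpinning the sites inside the cells, and we drop the edges inside $\cL$. This gives
$$\Gamma(Y',\zeta)\le\prod_{j=1}^J\prod_RZ_R^{\zeta_j}/Z_R^0,$$
where $R$ now ranges over all cells. On $\cL\setminus T$ we have $\zeta_j=\ind_{U_j}$. So the total variation of $\zeta_j$ around $\partial R$ is $O(|\partial R\cap T|)$, and $\nabla_R\zeta_j=\nabla_R\ind_{U_j}+O(|\partial R\cap T|)$. In Corollary~\ref{cor:lines}(ii), the factorials and these errors together contribute $e^{O(|\cL\cap T|\log L)}=e^{o(N)}$.

Finally, choose a site $x_R$ in each cell. Since $\chi_j$ takes values in $\cW=-\cW$,
\begin{align*}
\sum_R\tau(\nabla_R\ind_{U_j})&\ge-\sum_R\chi_j(x_R/N)\cdot\nabla_R\ind_{U_j}\\
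&=-\sum_{x\in\Z^2}\sum_{i=1}^2\chi_j(x/N)\cdot e_i\,\big(\ind_{U_j}(x+e_i)-\ind_{U_j}(x)\big)+O(L+|\cL\cap T|).
\end{align*}
Here we used that $U_j$ has $O(N)$ boundary edges, each with an endpoint in $T$. Summation by parts turns the last line into $N^{-1}\sum_{x\in U_j}\dv\chi_j(x/N)+o(N)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:raised}}
We may assume that $|F|\le1$ and $|g|\le1$.

\emph{Step 1: the cost of a profile.} Take $F_R=\Psi(A\cap R^\circ)$, so that $\Psi\le\prod_RF_R$. Writing $A'=A\cap R^\circ$, we have
$$1-F_R\ge p_1\sum_x\ind_{\{A'=\{x\}\}}+p_2\sum_{x\sim y}\ind_{\{A'=\{x,y\}\}},$$
where the second sum is over edges. Let $k\ge n$. By Proposition~\ref{prop:spikes}(ii), replacing $A'=S$ by $S\subset A'$ in these events changes their $\bP_D^k$-probabilities by a relative amount $O(L^2r^k)=o(1)$. Part (iii) then gives
$$\bE_D^k[F_R]\le\exp\big(-(1-o(1))f_kL^2\big),$$
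uniformly in $D$ and $k\ge n$. For $k<n$ the bound with $f_n$ holds, because $F_R$ is increasing. By \eqref{eq:lambda}, and since $f_n=O(1/N)$,
$$\sum_{R\text{ clean}}f_{s_R\vee n}L^2=N^2f_n-\frac1N\sum_{j\ge1}\lambda_{n+j}|U_j|+o(N).$$

Consider any sequence of profiles. The sets $U_j/N$, viewed as unions of squares of side $1/N$, have bounded perimeter. Along a subsequence they therefore converge in $L^1$ to sets $E_j\subset Q$, for all $j$. Apply Lemma~\ref{lem:upper}, optimize over $J$ and the fields $\chi_j$, and divide by the bound of Lemma~\ref{lem:lower}. Along this subsequence we obtain
\begin{equation}\label{eq:LD}
\limsup\frac1N\log\widetilde\bbP(\sigma)\le-\sum_{j\ge1}\big(\cE_{\mu_j}(E_j)-\cE_{\mu_j}(Q_{\mu_j})\big).
\end{equation}
Every term of the sum is nonnegative by Lemma~\ref{lem:var}.

\emph{Step 2: the labels are close to $u_N$.} Choose $m_1=m_1(\eps)$ such that $|Q\setminus Q_{\lambda_{H-m_1}}|\le\eps/100$ for all $(N,h)$. Put $m_0=m_1+1$ and $\delta=\eps/(100(m_1+2))$. For $\eps$-regular pairs and $H-m_1\le k\le H+1$, the numbers $\lambda_k$ lie in a compact subset of $(0,\infty)\setminus\{\lambda_c\}$ that depends only on $\beta$ and $\eps$. Let $I>0$ be the gap \eqref{eq:gap} for this set and this $\delta$.

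Choose $K$ so large that $\widetilde\bbP(\mathcal K^c)\le e^{-IN}$, using \eqref{eq:dens} and \eqref{eq:K}. Recall that there are $e^{o(N)}$ profiles. By \eqref{eq:LD}, outside an event of $\widetilde\bbP$-probability $e^{-IN+o(N)}$, the set $U_{k-n}/N$ differs from $Q_{\lambda_k}$ by area at most $2\delta$ for each of these $k$. In that case $s=u_N$ at all but $\eps N^2/20$ sites of $\Lambda$.

\emph{Step 3: local statistics.} For a clean cell with $s_R\ge n$, let
$$\Sigma_R=\sum_xg(x/N)\Big(F\big((\phi\vee0)(x+\cdot)-s_R\big)-\bE[F]\Big),$$
summed over those $x$ for which the summand depends only on $\phi|_{R^\circ}$. For the other clean cells put $\Sigma_R=0$. We have $|\Sigma_R|\le2L^2$. Theorem~\ref{th:lam} and $n\to\infty$ give $\bE_D^{s_R}[\Sigma_R]=o(L^2)$, uniformly in $D$. Hence $\bE_D^{s_R}[e^{\pm t\Sigma_R/L^2}]\le e^{2t^2+o(1)}$ for fixed $t$.

Apply Lemma~\ref{lem:upper} to these functions, with no vector fields and a small $t$, and sum over profiles. This gives
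$$\bP^n\Big(\mathcal K,\ \Big|\sum_R\Sigma_R\Big|>\eps N^2/2\Big)\le e^{-c\eps^2N^2/L^2}.$$
By \eqref{eq:dens}, this event is negligible under $\widetilde\bbP$ as well. On the good event of Step 2, $N^{-2}\sum_R\Sigma_R$ differs from $\Xi_N(\phi\vee0)$ by at most $\eps/2$. The proposition follows with $c=I/2$. \qed

\section{Theorems \ref{th:height}, \ref{th:shape} and \ref{th:zeros}: zero boundary conditions}\label{sec:zero}

\subsection{Few sites are low}
The next lemma starts from the lifting map used in \cite{FY}. Jensen's inequality replaces the tiling argument of that paper and works at every temperature.

\begin{lemma}\label{lem:edges}
Let $\nu_k$ be the number of edges inside $\Lambda_N$ whose two endpoints have height at most $k$. For all $h\in[0,h_w]$ and $k\ge0$, we have $\bbE_N^h[e^{cf_k\nu_k}]\le e^{4\beta N}$.
\end{lemma}

\begin{proof}
Let $A$ be the set of zeros in $\Lambda_N$. For $B\subset A$, raise $\phi$ by one on $\Lambda_N\setminus B$. This multiplies the weight by at least
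$$r^{4N}\,r^{4|B|-2e(B)}\,e^{-h(|A|-|B|)},$$
and the image determines $(\phi,B)$. Sum over $B$, viewing it as a Bernoulli subset of $A$ with density $p=r^4/(e^{-h}+r^4)\ge r^4/2$. Since $e^{-h}+r^4=1+e^{-h}p_1$, Jensen's inequality gives
$$e^{4\beta N}\ge\bbE_N^h\Big[(e^{-h}+r^4)^{|A|}e^{2\beta p^2e(A)}\Big]\ge\bbE_N^h\big[e^{c(p_1|A|+e(A))}\big].$$

Split the edges inside $\Lambda_N$ into a bounded number of classes, each consisting of disjoint and non-adjacent edges. The edges of one class are independent given the heights at all other sites. For such an edge $xy$, let $q$ be the conditional probability that $\phi(x)\vee\phi(y)\le k$.

Lowering $\phi(x)$ from $i$ to $0$ multiplies the weight by at least $r^{4i}$. Lowering the pair from $(i,j)$ to $(0,0)$ multiplies it by at least $r^{3i+3j}$. So $x\in A$ has conditional probability at least $cr^{4k}q$, and $\{x,y\}\subset A$ has conditional probability at least $cr^{6k}q$. The conditional mean of $\exp(c(p_1\ind_{x\in A}+\ind_{\{x,y\}\subset A}))$ is therefore at least $1+c'f_kq$. This in turn is at least the conditional mean of $\exp(c''f_k\ind_{\phi(x)\vee\phi(y)\le k})$. We obtain the claim for each class, and H\"older's inequality completes the proof.
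\end{proof}

To pass from edges to sites, put $\hat\phi(x)=\phi(x)\vee\min_{y\sim x}\phi(y)$. At most $2\nu_k+4N$ sites of $\Lambda_N$ have $\hat\phi\le k$. Hence, with probability at least $1-(H+1)e^{-N}$,
\begin{equation}\label{eq:hat}
|\{x\in\Lambda_N:\hat\phi(x)\le k\}|\le CN/f_k\qquad\text{for all }0\le k\le H.
\end{equation}
Now condition on $\phi$ at the odd sites and on $\hat\phi$ at the even sites, or vice versa. Then the differences $\hat\phi(x)-\phi(x)$ at the remaining sites are independent, and
\begin{equation}\label{eq:geom}
\hat\phi(x)-\phi(x)\ge i\quad\text{has conditional probability at most }r^{4i}.
\end{equation}
Indeed, the difference vanishes unless $\hat\phi(x)$ is the minimum $t$ of the neighboring heights. In that case the value $i$ has weight $r^{4i}$ for $i<t$, and the value $t$ has weight $e^hr^{4t}\le\sum_{i\ge t}r^{4i}$.

\begin{lemma}\label{lem:deficit}
For each $\eta>0$ there is $m$ such that, for large $N$ and all $h\in[0,h_w]$,
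$$\bbP_N^h\Big(\sum_{x\in\Lambda_N}(H-m-\phi(x))_+>\eta N^2\Big)\le e^{-N/2}.$$
\end{lemma}

\begin{proof}
We have $(H-2j-\phi)_+\le(H-j-\hat\phi)_++(\hat\phi-\phi-j)_+$. For $k\le H$, we have $Nf_k\ge cr^{-4(H-k)}$. So on the event \eqref{eq:hat}, the first terms sum to at most $Cr^{4j}N^2$. By \eqref{eq:geom} and Chernoff's bound, so do the second terms, except with probability $e^{-c_jN^2}$. Take $m=2j$ with $j$ large.
\end{proof}

\subsection{Proof of Theorem \ref{th:shape}}
(i) We may assume that $g\ge0$, so that $\Xi_N$ is increasing. Since $\bbP_N^h$ is dominated by $\bbP_{\Lambda_N}^{H-m,h}$, Proposition~\ref{prop:raised} bounds the probability of $\{\Xi_N>\eps\}$.

For the other direction, let $\Lambda^i=\llbracket1+i,N-i\rrbracket^2$ for $1\le i\le\delta N$. Let $\Xi^i$ be the analogue of $\Xi_N$ for this box, regarded as a function of $\phi|_{\Lambda^i}$. If $\delta$ is small, then $(N-2i,h)$ is $\eps/2$-regular and has the same $H$. Moreover $|\Xi^i-\Xi_N|\le\eps/2$ for large $N$, because $g$ is continuous and $Q_\lambda$ is continuous in $\lambda>\lambda_c$.

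Let $c$ and $m_0$ be given by Proposition~\ref{prop:raised} for $\eps/2$, and put $\eta=c/(8\beta)$. By Lemma~\ref{lem:deficit}, we can choose $m\ge m_0$ with the following property. Writing $n=H-m$, with probability at least $1-e^{-N/2}$ there is some $i\le\delta N$ such that
$$\sum_{x\in\partial\Lambda^i}(n-\phi(x))_+\le\eta N.$$
Fix $i$, and condition on such heights $\zeta$ outside $\Lambda^i$. Replacing $\zeta$ by $\zeta\wedge n$ increases the probability of the decreasing event $\{\Xi^i<-\eps/2\}$. Replacing $\zeta\wedge n$ by $n$ then changes all probabilities by a factor of at most $e^{2\beta\eta N}$. Hence
$$\bbP_N^h(\Xi_N<-\eps)\le e^{-N/2}+Ne^{cN/4}e^{-c(1-2\delta)N},$$
which proves (i).

(ii) Passing to a subsequence, we may assume that $x/N$ converges. Put $k=u_N(x)$, $d=\lfloor\delta N\rfloor$ and $N^\pm=N\pm d$. For $y\in\llbracket0,d\rrbracket^2$ we have $\Lambda_{N^-}+y\subset\Lambda_N\subset\Lambda_{N^+}-y$. By monotonicity in the domain,
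$$\bbE_{N^-}^h[F(\phi(x-y+\cdot)-k)]\le\bbE_N^h[F(\phi(x+\cdot)-k)]\le\bbE_{N^+}^h[F(\phi(x+y+\cdot)-k)].$$
If $\delta$ is small, then the pairs $(N^\pm,h)$ are $\eps/2$-regular, and $u_{N^\pm}(x\pm y)=k$ for all these $y$. Average over $y$ with a continuous nonnegative weight. By (i), both outer terms converge to $\bE[F]$. \qed

\subsection{Proof of Theorem \ref{th:height}}
Fix a small $\delta\le\eps$. Each $\lambda_k$ is linear in $N$, and $\lambda_k/\lambda_{k+1}\ge e^{4\beta}$. So we can find $(1-\delta)N\le N^-\le N\le N^+\le(1+\delta)N$ such that both pairs $(N^\pm,h)$ are $\delta/10$-regular. Their heights $H(N^\pm)$ lie in $[H^-,H^+]$ and differ from $H$ by at most one. The measure $\bbP_N^h$ lies stochastically between $\bbP_{N^-}^h$ and $\bbP_{N^+}^h$. We apply Theorem~\ref{th:shape}(i) to these two measures, with $F$ of the form $\ind_{\{\phi(0)\ge i\}}$ and with $g$ approximating the indicators of fixed sets. All the errors are $O(\delta)N^2$.

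(i) Since $u_{N^+}\le H+1$, the proportion of sites with $\phi\ge H+m$ is at most $\bP(\phi(0)\ge m-1)+O(\delta)$. For $j\ge1$, the sites with $u_{N^-}\le H(N^-)-j$ lie, after rescaling, outside $Q_\lambda$ with $\lambda=\lambda_ce^{4\beta(j-1)}$. This region has area at most $Cr^{8j}$. So the proportion of sites with $\phi\le H-m$ is at most
$$C\sum_{j=0}^{m-1}r^{8j}\,\bP(\phi(0)\le j+1-m)+Cr^{8m}+O(\delta).$$
By Proposition~\ref{prop:spikes}(ii), both proportions are at most $Cr^{4m}$ once $\delta$ is small.

(ii) We have $u_{N^+}\le H^+$ everywhere, and $u_{N^-}\ge H^-$ on $N^-Q_{\lambda_c}$. So among the sites of $NQ_{\lambda_c}$, the proportion above $H^+$ is at most $\bP(\phi(0)>0)+O(\delta)$. The proportion below $H^-$ is at most $\bP(\phi(0)<0)+O(\delta)$. This proves (ii).

Finally, Peierls' argument gives $\bP(\phi(0)=0)\to1$ as $\beta\to\infty$. Applied to \eqref{eq:G}, it also gives $(\beta-\log3)|v|_1\le\tau(v)\le\beta|v|_1$. Hence $|Q_{\lambda_c}|=1-\Delta/\lambda_c^2\to1$, and so $\varrho\to1$. \qed

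\subsection{Proof of Theorem \ref{th:zeros}}
At $h=h_w$ we have $f_k\asymp r^{6k}$ and $r^{6H}\asymp1/N$. On the event \eqref{eq:hat},
$$\sum_{x\in\Lambda_N}r^{4\hat\phi(x)}\le CN\sum_{k=0}^Hr^{-2k}+N^2r^{4H}\le CN^{4/3}.$$
By \eqref{eq:geom}, the zeros of one parity are conditionally independent, and $x$ is a zero with conditional probability at most $r^{4\hat\phi(x)}$. Chernoff's bound gives the upper bound.

For the lower bound, apply Theorem~\ref{th:height}(i) with a large fixed $m$. With probability at least $1-e^{-cN}$, at least $N^2/4$ even sites have all four neighbors within $m$ of $H$. Given the odd sites, these sites are independent. Each is an isolated zero with conditional probability at least $cr^{4(H+m)}\ge c'N^{-2/3}$. A second application of Chernoff's bound completes the proof. \qed

\end{document}
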